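# Sharp $L^p$ Sobolev regularity of averages over real-analytic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition, endpoint included, for a fractional Radon transform over an arbitrary real-analytic hypersurface in $\mathbb R^{n+1}$ to map $L^p$ to $L^p_\beta$. It is valid for $\beta$ below an explicit threshold depending only on $n$ and $p$. This threshold is optimal for $p\ge 2n$, and optimal up to a factor $1+O(n^{-1/2})$ for every $p$. We also enlarge the region in Greenblatt's Newton polyhedron theorem and answer his endpoint question in the interior of the sharp range of $p$. One of our examples disproves the Iosevich–Sawyer hyperplane conjecture, in its local form, in $\mathbb R^9$.

## 1. Introduction

Let $S\not\equiv0$ be real-analytic near $0\in\mathbb R^n$, with $S(0)=0$ and $\nabla S(0)=0$. Split $t$ into blocks $\mathbf t_k\in\mathbb R^{l_k}$, fix $0\le\alpha_k<l_k$, and put
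$$\Omega(t)=\prod_k|\mathbf t_k|^{-\alpha_k},\qquad d\mu=\Omega\,dt .$$
Call $K$ *admissible* if it is $C^1$ off the coordinate hyperplanes and $|K|+\sum_i|t_i\partial_iK|\lesssim\Omega$. As in [G1], let
$$Tf(x,x_{n+1})=\int f(x-t,\,x_{n+1}-S(t))\,K(t)\,dt .$$
Throughout, $1<p<\infty$, $q=\max(p,p')$, $N=n+1$, and $0\in\mathbb N$.

Let $S^*(t)=\sum_v|t^v|$, summed over the vertices of the Newton polyhedron of $S$. Let $o(S)$ be the largest order of a zero in $(\mathbb R\setminus\{0\})^n$ of the polynomial of a compact face, and put $\bar o=\max(o(S),2)$. Near the origin, $\mu\{S^*<\varepsilon\}\approx\varepsilon^{a_0}|\log\varepsilon|^{d_0}$ by [G1, Lemma 2.1]. Put $g=\min(a_0,\min_k(l_k-\alpha_k))$. Let $h$ be the exponent analogous to $a_0$ for $|S|$.

### Previous results

The best general results I know are due to Greenblatt. They give $T:L^p\to L^p_\beta$ in the following cases.

* For admissible $K$, when $\beta<\min\big(g,\frac2{\bar o q}\big)$. This is the main theorem of [G1], which also asks what happens at $\beta=g$ for $p\ne2$.
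* For smooth $K$, when $\beta<\min\big(h,\frac2{(n+1)q}\big)$ [G2]. This rests on sharp Fourier decay for $h<\frac1{n+1}$ [G3].
* For $n=2$ and smooth $K$, when $\beta<\min(h,\frac1q)$ [G4]; that paper also treats some one-parameter singular densities. For a wide class of analytic weights in $n=2$, the recent paper [G5] has $\frac2{3q}$ in place of $\frac1q$.

Curves are treated by Christ [Ch] and by Ko, Lee and Oh [KLO]. Sharp Fourier decay for smooth densities is known in $\mathbb R^3$ (see [IKM]) and for certain hypersurfaces with vanishing Gaussian curvature in $\mathbb R^4$ [IT].

### New results

For $0<\beta<1$, consider the condition
$$(H_\beta)\qquad \beta\le\min_k(l_k-\alpha_k),\quad\text{and}\quad \mu\{|S|<\varepsilon\}\lesssim\varepsilon^\beta\ \text{ on some neighborhood of }0 .$$
Let $(H^*_\beta)$ be the same condition with $S^*$ in place of $|S|$. Since $|S|\lesssim S^*$, it is implied by $(H_\beta)$. For $n\ge2$ put
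$$\Gamma_n(q)=\min\Big\{\frac1q,\ \frac1{n-1}\Big(\frac12+\frac1q-\frac1n\Big)\Big\}.$$
Thus $\Gamma_n(2)=1/n$, and $\Gamma_n(q)=1/q$ if $q\ge2n$ or $n=2$.

**Theorem 1.** *Suppose that either*

**(a)** *$n\ge2$, $0<\beta<\Gamma_n(q)$, and $(H_\beta)$ holds; or*

**(b)** *$0<\beta<\min(1/q,1/\bar o)$ and $(H_\beta^*)$ holds.*

*Then $T:L^p\to L^p_\beta$ for all admissible $K$ supported in a sufficiently small neighborhood of $0$.*

*Conversely, suppose $K\ge0$, $K\gtrsim\Omega$ near $0$, $0<\beta<1$, and $T:L^p\to L^p_\beta$. Then $(H_\beta)$ and $(H^*_\beta)$ hold.*

Part (b) enlarges the region of [G1] to $\beta<\min(g,1/\bar o,1/q)$. When $g<1/\bar o$, the sharp range grows from $q<2/(\bar og)$ to $q<1/g$. In that range, for $K$ as in the converse, **the endpoint estimate $L^p\to L^p_g$ holds if and only if $a_0>g$ or $d_0=0$.**

Part (a) does not involve $o(S)$ at all. It strictly improves [G2] for every $p$, including $p=2$, and it improves the threshold by a factor $(n+1)/2$ when $q\ge2n$. For $n=2$ it adds the endpoint and multiparameter kernels to [G4].

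The bound $1/q$ cannot be raised, because it is optimal for plane curves and hence for cylinders over them. The example $S=(t_1-t_2)^k$ shows that $1/\bar o$ cannot be raised. The next theorem shows that the second term in $\Gamma_n$ is also a real obstruction.

**Theorem 2.** *Let all $\alpha_k=0$.*

**(a)** *Let $n=r+d$ with $r\ge2$ and $d\ge3$. Put $\gamma=(\frac12+\frac1q)/(r+1)$, and let $k<(d-2)/(2\gamma)$ be a positive even integer. There are polynomials $S$ and numbers $\beta<\delta$, with $\delta$ arbitrarily close to $\gamma+1/k$, with the following property. One has $|\{|S|<\varepsilon\}|\lesssim\varepsilon^\delta$ for small $\varepsilon$, but every neighborhood of $0$ supports an admissible $K$ for which $T$ does not map $L^p$ to $L^p_\beta$.*

**(b)** *For $t=(s,x_2,x_3,x_4,u)\in\mathbb R^8$, with $u\in\mathbb R^4$, let*
$$S=s^{500}+\sum_{j=2}^4(x_j-s^j)^{100}+(|u|^2-s^{109})^4,\qquad\Sigma=\{(t,1+S(t))\}.$$
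*Then $\operatorname{dist}(\cdot,H)^{-1/p}\in L^1_{\rm loc}(\Sigma)$ for every affine hyperplane $H$ and every $p>2$. However, if $0\le K\in C_c^\infty$ and $K(0)>0$, the operator*
$$\mathcal Mf(x)=\sup_{\lambda>0}\Big|\int f\big(x-\lambda(t,1+S(t))\big)K(t)\,dt\Big|$$
*is unbounded on $L^p(\mathbb R^9)$ when $\frac1p>\frac12-\frac1{25050}$.*

In (a), take $d=\lceil\sqrt n\rceil$ and $k$ maximal. Then $\gamma+1/k=(1+O(n^{-1/2}))(\frac12+\frac1q)/n$. So **$\Gamma_n(q)$ is optimal up to a factor $1+O(n^{-1/2})$, uniformly in $q$.** The exact threshold for $n\ge3$ and $q<2n$ remains open.

Iosevich and Sawyer [IS] conjectured that the integrability in (b), for hyperplanes missing the origin, implies $L^p$ boundedness of $\mathcal M$ when $p>2$; see [IKM] for $\mathbb R^3$. Part (b) refutes this. It does not refute a version requiring bounds uniform in $H$.

By duality we assume from now on that $p=q\ge2$.

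## 2. Sublevel sets and necessity

If $t_i$ belongs to the block $\mathbf t_k$ and $\beta<1$, direct integration shows that locally
$$\mu\{|t_i|<\varepsilon\}\lesssim\varepsilon^\beta\iff\beta\le l_k-\alpha_k .\tag{1}$$
Let $\mathcal V=\operatorname{span}(t_1,\dots,t_n,S)$, a space of dimension $N$. Under $(H_\beta)$, every nonzero $f\in\mathcal V$ satisfies
$$\mu\{|f|<\varepsilon\}\lesssim_f\varepsilon^\beta\quad\text{near }0.\tag{2}$$
Indeed, if $f$ is not a multiple of $S$, then $\partial_if(0)\neq0$ for some $i$. The sublevel set then meets each $t_i$-line in length $O(\varepsilon)$. Since $\Omega$ is nonincreasing in $|t_i|$, (2) follows from (1).

Now write $Tf=f*\nu$ and suppose $T:L^p\to L^p_\beta$. Then $|\hat\nu(\xi)|\lesssim|\xi|^{-\beta}$. If $\nu\ge0$ and $\beta<1$, testing against a Fejér kernel gives, for unit vectors $\omega$,
$$\nu\{|x\cdot\omega|<\varepsilon\}\lesssim\varepsilon\int_{|\lambda|<1/\varepsilon}|\hat\nu(\lambda\omega)|\,d\lambda\lesssim\varepsilon^\beta .$$
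Taking the coordinate directions and using (1) proves the converse in Theorem 1.

## 3. Summing over scales without loss

The *square-function bound* of a family of operators $(U_j)$ is the norm of $(f_j)\mapsto(U_jf_j)$ on $L^q(\ell^2)$.

The next lemma is in the spirit of Seeger [Se]. Our dilations may fix some coordinates. To allow this, we combine an argument of Burkholder [Bu] with one of Herz and Rivière [HR].

**Lemma 3.** *Let $b\in\mathbb N^N$ with $b_k\ge1$, and let $\delta_j=\operatorname{diag}(2^{-jb_1},\dots,2^{-jb_N})$. Let $B\ge2$ and $\sigma\in\mathbb Z$. Suppose that the $\hat u_j$, $j\ge0$, are supported in $\{2^{\sigma-1}\le|\xi_k|\le2^{\sigma+1}\}$, that*
$$|u_j(x)|+|\nabla u_j(x)|\le B(1+|x|)^{-N-2},$$
*and that the convolutions with $u_j$ have square-function bound at most $A$, where $A\ge1/B$. Then $v_j=|\det\delta_j|^{-1}u_j\circ\delta_j^{-1}$ satisfies*
$$\Big\|\sum_jv_j*f\Big\|_q\lesssim A\log B\,\|f\|_q .$$

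*Proof.* We may assume that $B$ is a power of $2$ and that the family is finite. By Littlewood–Paley theory in $x_k$, it suffices to estimate $g_j=v_j*f_j$ in $L^q(\ell^2)$. Let $2^L=B^4$. We restrict $j$ to one residue class modulo $L$ and prove the bound $O(A)$.

Multiply $u_j$ by a smooth cutoff $\chi(x/B^2)$ supported in $|x|\le B^2$. This is an average of modulations, so the square-function bound remains $O(A)$. The resulting error in $g_j$ is $O(B^{-1}M_sf_j)$, where $M_s$ is the strong maximal operator. The Fefferman–Stein inequality handles such errors. So assume that $u_j$ is supported in $|x|\le B^2$.

Write $x=(x',x'')$, where $x''$ collects the coordinates with $b_i>0$. Let $E_j$ be averaging in $x''$ over the dyadic boxes with sides $B^22^{-jb_i}$. The gradient bound gives $|g_j-E_{j+L}g_j|\lesssim B^{-1}M_sf_j$.

Put $G_j=|E_{j+L}g_j|^2$ and $r=q/2$. Telescoping gives
$$\Big(\sum_jG_j\Big)^r\lesssim\sum_jG_j^r+\sum_j\Big(\sum_{i<j}G_i\Big)^{r-1}G_j .$$
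The inner sum is constant on the boxes defining $E_j$, and $E_jG_j\le E_j|g_j|^2$. Integrating and using Hölder's inequality, we get
$$\Big\|\sum G_j\Big\|_r\lesssim\Big(\sum\|g_j\|_q^q\Big)^{1/r}+\Big\|\sum E_j|g_j|^2\Big\|_r .\tag{3}$$
The first term is $O(A^2\|(f_j)\|^2_{L^q(\ell^2)})$.

For the second term we use the mixed-norm inequality
$$\Big\|\sum_j\int|u_j*h_j(x',y)|^2dy\Big\|_{L^r(dx')}\lesssim A^2\Big\|\sum_j\int|h_j(x',y)|^2dy\Big\|_{L^r(dx')}.\tag{4}$$
To prove it, extend the square-function bound to $L^2(dy)$-valued functions by Khintchine's inequality. Apply this to $F_j(x)=1_{|x''|\le R}\,h_j(x',x''+\cdot)$. For $|x''|\le R-B^2$ we have $u_j*F_j(x)=(u_j*h_j)(x',x''+\cdot)$. Letting $R\to\infty$ gives (4).

Fix $x''$, and let $Q_j$ be the box of $E_j$ containing it. The values of $g_j$ over $Q_j$ depend only on the values of $f_j$ over $3Q_j$. Apply (4) to $h_j=(1_{3Q_j}f_j)\circ\delta_j$ to obtain
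$$\Big\|\sum E_j|g_j|^2(\cdot,x'')\Big\|_{L^r(dx')}\lesssim A^2\Big\|\sum\frac1{|Q_j|}\int_{3Q_j}|f_j(\cdot,y)|^2dy\Big\|_{L^r(dx')}.$$
Now take $L^r$ norms in $x''$. By duality and the strong maximal theorem on $L^{r'}$, the right side becomes $O(A^2\|\sum|f_j|^2\|_r)$. With (3), this proves the lemma. ∎

Fix a cube $Y\subset\mathbb R^n$. An *amplitude* is a function $\psi$ supported in $Y$ with $\|\psi\|_{C^1}\le1$. For $\Psi:Y\to\mathbb R^N$ let
$$A[\Psi,\psi]f(x)=\int f(x-\Psi(z))\psi(z)\,dz .$$
Let $P$ be convolution with a kernel of $L^1$ norm $O(1)$. Denote by $\mathcal R_q(P,\Psi)$ the supremum, over sequences of amplitudes $(\psi_i)$, of the square-function bound of $(PA[\Psi,\psi_i])_i$. We estimate it in two ways.

**(R1)** Minkowski's inequality gives $\mathcal R_\infty\lesssim1$. By Plancherel's theorem, $\mathcal R_2$ is the supremum of the multipliers. Bounds for $\mathcal R_q$ interpolate.

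**(R2)** Fix a direction. Suppose $f\mapsto P\int_If(\cdot-\Psi(z))\,ds(z)$ has $L^q$ norm at most $C_0$ for every segment $I\subset Y$ in that direction. Then $\mathcal R_q(P,\Psi)\lesssim C_0$.

To see (R2), write $\psi_i(s)=\int\psi_i'(s_0)1_{s>s_0}\,ds_0$ on each line. Then use Minkowski's inequality and the Marcinkiewicz–Zygmund extension of a single operator to $L^q(\ell^2)$.

Let $P_\ell$, $\ell\ge0$, be the usual inhomogeneous Littlewood–Paley projections. Let $\mathbf 1_i$ be the $i$th unit vector.

**Proposition 4.** *Let $\mathcal J\subset\mathbb N^n$ be nonempty with $\mathcal J+\mathbb N^n\subset\mathcal J$. Let $m_1,\dots,m_N\in\mathbb N^n$, $a\in\mathbb R^n$, $e\in[0,\infty)^n$ and $0<\beta<\gamma\le1$. Put $D_j=\operatorname{diag}(2^{-j\cdot m_k})_k$. Let $\Psi_j:Y\to\mathbb R^N$, $j\in\mathcal J$, be uniformly bounded. Assume:*

* **(P1)** $\|\Psi_{j+\mathbf 1_i}-\Psi_j\|_\infty\lesssim2^{-j_i}$.
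* **(P2)** $\mathcal R_q(P_\ell,\Psi_j)\lesssim2^{j\cdot e-\gamma\ell}$.
* **(P3)** $\sum_{j\in\mathcal J,\ j\cdot m_k\ge t}2^{-j\cdot a}\lesssim2^{-\beta t}$ *for all $k$ and all $t\ge0$.*
* **(P4)** *If $e_i>0$, then $a_i>\beta m_{k,i}+e_i$ for all $k$.*

*Then $T_0=\sum_j2^{-j\cdot a}A[D_j\Psi_j,\psi_j]$ maps $L^q$ to $L^q_\beta$, uniformly in the amplitudes $\psi_j$.*

*Proof.* By (P3), $a_i>0$ and $a_i\ge\beta m_{k,i}$. For each $k$, equality holds for at most one $i$. Otherwise the sum in (P3) would contain $\gtrsim t$ terms of size $\approx2^{-\beta t}$.

In particular, $T_0$ is bounded on $L^q$. By the Marcinkiewicz multiplier theorem, it remains to bound $|\partial_k|^\beta T_0$ for each $k$.

Decompose $|\partial_k|^\beta=\sum_{\sigma\in\mathbb Z}2^{\beta\sigma}Q_\sigma$, where the symbol of $Q_\sigma$ is a fixed bump function of $2^{-\sigma}\xi_k$. Let $U^D$ denote the operator whose kernel is the pushforward by $D$ of the kernel of $U$. It has the same $L^q$ norm as $U$. Then
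$$|\partial_k|^\beta T_0=\sum_{\ell\ge0}\sum_{\sigma\le\ell+2}2^{\beta\sigma}\sum_j2^{-j\cdot(a-\beta m_k)}\big(Q_\sigma P_\ell A[\Psi_j,\psi_j]\big)^{D_j}.$$
If $a_i>\beta m_{k,i}+e_i$ for all $i$, the norms are summable by (P2).

Otherwise exactly one index fails this inequality, say $i=1$, and then $a_1=\beta m_{k,1}$ and $e_1=0$. Fix $\ell$, $\sigma$ and $j_2,\dots,j_n$. By (P1), $\Psi_j$ converges uniformly to some $\Psi_\infty$ as $j_1\to\infty$. This limit inherits (P2).

Replacing $\Psi_j$ by $\Psi_\infty$ changes $P_\ell A[\Psi_j,\psi_j]$ by $O(2^{\ell-j_1})$ in norm. Make this replacement for $j_1>2\ell$, and estimate the remaining terms individually. It follows that the family $(Q_\sigma P_\ell A[\Psi_j,\psi_j])_{j_1}$ has square-function bound $O((1+\ell)2^{j\cdot e-\gamma\ell})$.

Lemma 3 applies with $b=(m_{1,1},\dots,m_{N,1})$ and $\log B\approx1+\ell+|\sigma|$. So the sum over $j_1$ of the rescaled operators has norm
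$$\lesssim(1+\ell+|\sigma|)^2\,2^{j\cdot e-\gamma\ell}.$$
The remaining sums over $j_2,\dots,j_n$, $\sigma$ and $\ell$ converge geometrically. ∎

## 4. Proof of Theorem 1(b)

After reflections and a dilation, we may work in the positive orthant and assume that the Taylor series of $S$ converges absolutely on $[-4,4]^n$. Decompose $K$ smoothly over the boxes $t=2^{-J}z$, where $z\in Y=[\frac12,2]^n$, $J\in\mathbb N^n$, and all $J_l\ge J_0$ for a large $J_0$.

Subdivide $[0,\infty)^n$ into finitely many unimodular simplicial cones, refining both the normal fan of the Newton polyhedron and the hyperplanes $J_l=J_{l'}$ [F, §2.6]. Assign each $J$ to one cone.

In a cone with generators $b^1,\dots,b^n$, write $J=\sum j_ib^i$, and let $\mathcal J$ be the set of $j\in\mathbb N^n$ for which all $J_l\ge J_0$. One vertex $v$ of the polyhedron minimizes every $\langle b^i,\cdot\rangle$. Set $m_{l,i}=b^i_l$ for $l\le n$, and $m_{N,i}=\langle b^i,v\rangle$.

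On the $j$th box, $t_l\approx2^{-j\cdot m_l}$ and $S^*\approx2^{-j\cdot m_N}$. The box has $\mu$-measure $\approx2^{-j\cdot a}$ for a fixed $a$. So the cone contributes an operator of the form in Proposition 4, with $\Psi_j(z)=(z,S_j(z))$ and
$$S_j(z)=2^{j\cdot m_N}S(2^{-J}z)=\sum_\alpha c_\alpha z^\alpha\prod_i2^{-j_i\langle b^i,\alpha-v\rangle}.$$
The numbers $\langle b^i,\alpha-v\rangle$ are nonnegative integers. Hence the $S_j$ are uniformly smooth and (P1) holds. Condition (P3) follows from $(H^*_\beta)$ and (1). It remains to prove (P2) with $e=0$, for every $\gamma<\min(1/q,1/\bar o)$.

Split $P_\ell$ smoothly into a part where $|\xi_N|\ll|\xi|$ and a part where $|\xi_N|\approx2^\ell$. For the first part, one integration by parts and (R1) give the bound $2^{-2\ell/q}$.

For the second part we use [G1, Lemma 2.2], which in these coordinates gives
$$\sum_{2\le|\alpha|\le\bar o}|\partial^\alpha S_j|\gtrsim1\quad\text{on }Y.$$
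Localize to $O(1)$ small cubes. On each there are a direction and an integer $2\le k\le\bar o$ such that the restriction $\phi$ of $S_j$ to any segment in that direction has $|\phi^{(k)}|\gtrsim1$. By van der Corput's lemma, the corresponding operator in (R2) has $L^2$ norm $O(2^{-\ell/\bar o})$.

If $\bar o>2$, we also use the standard decomposition for plane curves. For $i\le\ell$, the set where $|\phi''|\approx2^{-i}$ consists of $O(1)$ intervals of total length $O(2^{-i/(\bar o-2)})$. Its contribution has $L^\infty$ norm $O(2^{-i/(\bar o-2)})$ and $L^2$ norm $O(2^{-(\ell-i)/2})$. Hence its $L^{\bar o}$ norm is $O(2^{-\ell/\bar o})$. The set where $|\phi''|\le2^{-\ell}$ has length $O(2^{-\ell/\bar o})$.

So in all cases the $L^{\bar o}$ norm is $O((1+\ell)2^{-\ell/\bar o})$. Interpolating with $L^2$ or $L^\infty$ gives the $L^q$ bound $O((1+\ell)2^{-\ell\min(1/q,1/\bar o)})$. Now (R2) gives (P2). ∎

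## 5. Proof of Theorem 1(a)

We first foliate the surface by nondegenerate curves, which gives Fourier decay of order $1/(n+1)$ on each piece. We then use one fixed direction $\omega$. Either the phase oscillates along $\omega$, or the piece can be lengthened along $\omega$ inside a sublevel set and therefore has small measure.

Let $M\ge2$ be the order of vanishing of $S$ at $0$. Fix a unit vector $\omega$ with $|S(s\omega)|\approx|s|^M$. Since $|S|\lesssim|t|^M$ and $\Omega\gtrsim1$, condition $(H_\beta)$ forces
$$\beta\le n/M.\tag{5}$$

### 5.1. Charts

Call a germ *monomial* if it equals $y^m$ times a nonvanishing analytic function. Write $m<m'$ if $m\le m'$ componentwise and $m\ne m'$.

We use Hironaka's theorem in the following form (see [BM2]). Given finitely many nonzero analytic germs, there is a proper analytic map from a manifold onto a neighborhood of $0$, which is an isomorphism off their zeros, and in suitable local coordinates the pulled-back germs and the Jacobian are monomial. If the nonzero differences of the germs are included in the list, the exponents are totally ordered [BM1, Lemma 4.7].

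The next lemma is modelled on the use of resolution in [G3].

**Lemma 5.** *Integration over a small neighborhood of $0$ is a finite sum of integrals, with smooth cutoffs, over analytic charts $t=\pi(y)$ with $\pi(0)=0$, each having the following properties.*

1. *The map $\pi$ is injective off the coordinate hyperplanes, and $\det D\pi$ is monomial.*
2. *The space $\mathcal V$ has a basis with $f_k\circ\pi=y^{m_k}U_k$, $U_k(0)\ne0$, and $0<m_1<\dots<m_N$.*
3. *The function $(\partial_\omega S)\circ\pi$ is monomial. The nonzero quotients $(\partial_\omega f_k/f_k)\circ\pi$ are Laurent monomials times units, with totally ordered exponents.*

*Each chart may be required to be as small as we wish, in terms of its germ.*

*Proof.* We apply Hironaka's theorem repeatedly, working near each point over the previous center. We always include the previous coordinates in the list, so that monomials stay monomial.

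Start with $\mathcal V_1=\mathcal V$. Given $\mathcal V_k$, monomialize a basis with ordered exponents, and let $f_k$ be a basis element of least exponent. Then $f/f_k$ is analytic for all $f\in\mathcal V_k$. Let $\mathcal V_{k+1}$ be the hyperplane of those $f$ for which $f/f_k$ vanishes at the center. This vanishing persists under later steps. After $N$ steps we have property 2.

One further step, applied to $\partial_\omega S$, the nonzero products $f_l\,\partial_\omega f_k$ and their differences, gives property 3. The fibers are compact at each step, so finitely many charts of the prescribed sizes suffice. Partitions of unity give the cutoffs. ∎

Fix a chart, restrict to the orthant $y_i>0$, and omit $\pi$ from the notation. Use $f_1,\dots,f_N$ as linear coordinates on $\mathbb R^N$.

By property 2, each $t_l$ is monomial, with exponent among the $m_k$. Hence $|y_i\partial_{y_i}t_l|\lesssim|t_l|$ and $d\mu\approx y^a\prod dy_i/y_i$ for some $a$. It also follows that $|K|+\sum|y_i\partial_{y_i}K|\lesssim\Omega$.

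Decompose dyadically, with $y_i=2^{z_i-j_i}$, $z\in Y=[-1,1]^n$, and all $j_i\ge j_0$ for a large $j_0$. We obtain an operator as in Proposition 4, with
$$\Psi_{j,k}(z)=2^{j\cdot m_k}f_k=2^{m_k\cdot z}\,U_k(2^{z-j}).$$
These maps are uniformly smooth on $3Y$. Condition (P1) is clear, and (P3) follows from (2) and property 1.

### 5.2. Curves

Let $X=\sum_i\partial_{z_i}$. Along lines in the direction $X$, the map $\Psi_j$ is a small smooth perturbation of a curve $(c_k2^{|m_k|s})_k$ with $|c_k|\approx1$. The numbers $|m_k|=\sum_im_{k,i}$ are distinct and positive. By the Vandermonde determinant,
$$|\det(X\Psi_j,\dots,X^N\Psi_j)|\approx1.\tag{6}$$

We use the theorem of Ko, Lee and Oh [KLO, Theorem 1.1]:

> *Let $G$ be a smooth curve in $\mathbb R^N$, $N\ge3$, with $\det(G',\dots,G^{(N)})\ne0$. Averaging over $G$ with a smooth cutoff maps $L^q$ to $L^q_{1/q}$ for $2(N-1)<q<\infty$.*

In their proof the constant depends only on upper bounds for finitely many derivatives and a lower bound for the determinant.

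To use (R2) we need sharp cutoffs. Since $|X\Psi_{j,1}|\approx1$, an arc is cut out by an indicator $1_{[c,d]}(x_1)$. Replace it by a smoothed version $\chi$ with $\hat\chi$ supported in $[-2^{\ell-3},2^{\ell-3}]$, with $\|\hat\chi\|_1\lesssim1+\ell$, and with $\|\chi-1_{[c,d]}\|_1\lesssim2^{-\ell}$. The error is a measure of mass $O(2^{-\ell})$. Multiplication by $\chi(x_1)$ is a superposition of modulations that keep frequencies of size $2^\ell$ at that size. Thus (R2) gives
$$\mathcal R_q(P_\ell,\Psi_j)\lesssim(1+\ell)2^{-\ell/q}\qquad(q>2n).\tag{7}$$

### 5.3. The direction $\omega$

By property 1, the lift of $\partial_\omega$ to the chart has monomial denominators. Choose $w\in\mathbb Z^n$ so that
$$Z:=y^w\partial_\omega=\sum_lc_l(y)\,y_l\partial_{y_l},$$
where the $c_l$ are analytic and no $y_i$ divides all of them. The functions $Zf_k/f_k$ are analytic. By property 3, there is $\kappa\in\mathbb N^n$ such that
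$$\max_k|Zf_k/f_k|\approx y^\kappa.\tag{8}$$
Put $\theta=\theta_j=2^{-j\cdot\kappa/n}\le1$.

**Lemma 6.** *For $R=|\eta|\ge2$ and every amplitude $\psi$,*
$$\Big|\int e^{i\eta\cdot\Psi_j}\psi\,dz\Big|\lesssim\min\big\{R^{-1/(n+1)},\ (R\theta)^{-1/n}\log R\big\}.$$

*Proof.* Let $\phi=\eta\cdot\Psi_j$. By (6), $\sum_{k=1}^{n+1}|X^k\phi|\gtrsim R$, so van der Corput's lemma gives the first bound. This implies the second bound if $R\theta^{n+1}\le1$. We therefore put $\Lambda=R\theta^n$ and assume $\Lambda\theta>1$.

Suppose some $|\eta_k|\le cR$, where $c$ is a small constant. Along $X$-lines, $\phi$ is then a small perturbation of a sum of $n$ exponentials. Hence $\sum_{k=1}^n|X^k\phi|\gtrsim R$, and the integral is $O(R^{-1/n})$.

Now suppose all $|\eta_k|>cR$. Write $\partial_\omega f_k=p_k+b_k\partial_\omega S$ with constants $p_k,b_k$. Since $\partial_\omega S(0)=0$, we have $|\partial_\omega f_k|\approx|p_k|+|b_k\partial_\omega S|$. Also
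$$Z\phi=y^w(P+Q\,\partial_\omega S),\qquad P=\sum_k2^{j\cdot m_k}\eta_kp_k,\quad Q=\sum_k2^{j\cdot m_k}\eta_kb_k .$$
For large $j_0$, each of these two sums is dominated by its last nonzero term. So (8) gives $y^w(|P|+|Q\,\partial_\omega S|)\approx\Lambda$.

The two terms in $Z\phi$ are monomials of different total degrees, because $\partial_\omega S$ is monomial and vanishes at $0$. Consequently
$$|Z\phi|+|XZ\phi|\gtrsim\Lambda,\qquad|\partial_z^\alpha Z\phi|\lesssim_\alpha\Lambda .$$

In the variable $z$, the field $Z$ is uniformly smooth, although it may vanish. Change variables by its flow $e^{vZ}$, and average over $v$ in a small fixed interval. The new amplitude is bounded in $C^1$. On each $X$-line, parametrized by $s$, the new phase $F(s,v)=\phi(e^{vZ}z(s))$ satisfies
$$|\partial^\alpha F|\lesssim R,\quad\sum_{k=1}^{n+1}|\partial_s^kF|\gtrsim R,\qquad|\partial^\alpha F_v|\lesssim\Lambda,\quad|F_v|+|F_{sv}|\gtrsim\Lambda .$$

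Cut the $(s,v)$-domain into $O(1)$ small squares, on each of which a single term in each lower bound is large. If $|F_s|\gtrsim R$ or $|F_v|\gtrsim\Lambda$, integration by parts gives $O(\Lambda^{-1})$.

On the other squares, $|F_{sv}|\gtrsim\Lambda$ and $|\partial_s^kF|\gtrsim R$ for some $2\le k\le n+1$. Fix $v_0$ in the square and let $I=\{s:|F_s(s,v_0)|\le C\Lambda\}$, with $C$ large. This set consists of $O(1)$ intervals, and $|I|\lesssim(\Lambda/R)^{1/n}=\theta$.

Off $I$, for every $v$, we have $|F_s|\ge\Lambda$, and $F_s$ has $O(1)$ intervals of monotonicity. That part contributes $O(\Lambda^{-1})$.

On $I$, apply the Cauchy–Schwarz inequality in $v$. The phase $F(s,v)-F(s',v)$ has first $v$-derivative of size $\gtrsim\Lambda|s-s'|$ and second $v$-derivative $O(\Lambda|s-s'|)$. So the square of this contribution is
$$\lesssim\iint_{I\times I}\frac{ds\,ds'}{1+\Lambda|s-s'|}\lesssim\theta\Lambda^{-1}\log R .$$

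Since $\Lambda\theta>1$ and $n\ge2$, all the contributions are bounded by a constant times
$$\theta(\Lambda\theta)^{-1/2}\log R\le\theta(\Lambda\theta)^{-1/n}\log R=(R\theta)^{-1/n}\log R .\qquad∎$$

The loss in $\theta$ is repaid by the measure of the pieces.

**Lemma 7.** *If $\kappa_i>0$, then $a_i\ge\beta m_{k,i}+\beta\kappa_i/n$ for every $k$.*

*Proof.* Choose a small point $y^0$ with $y^0_i=0$ and all other coordinates positive, such that $c_l(y^0)\ne0$ for some $l$. For a small fixed $c$ and $\rho\to0$, let $B_\rho$ be the image under $\pi$ of the box
$$\rho<y_i<2\rho,\qquad|y_{i'}-y^0_{i'}|<c\quad(i'\ne i).$$
Then $\mu(B_\rho)\approx\rho^{a_i}$. Put $W=\rho^{w_i}$, $\tau=\rho^{\kappa_i}$ and $L=\tau^{-1/M}$.

Every line parallel to $\omega$ meets $B_\rho$ in $O(1)$ intervals, by uniform finiteness for subanalytic families [BM1, §3]. On each interval, $\log y_l$ is monotone, has speed $\approx1/W$, and has oscillation $O(1)$. So the intersection has length $O(W)$. Therefore the set
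$$B_\rho^+=B_\rho+\{s\omega:|s|\le LW\}$$
satisfies $|B_\rho^+|\gtrsim L|B_\rho|$.

Let $f$ be one of $f_1,\dots,f_N,t_1,\dots,t_n$, and let $H_f$ be its size on $B_\rho$. Since the coefficients of $Z$ are bounded, each point of $B_\rho$ lies on an $\omega$-segment of length $\approx W$ inside the image of a slightly larger box. By (8) and property 2,
$$|\partial_\omega f|\lesssim\tau H_f/W$$
on that segment. Taking $f$ linear with $\partial_\omega f\neq0$ gives $W\lesssim\tau$, so $LW\to0$.

Near the origin, $\partial_\omega f$ is zero, a unit, or a multiple of $\partial_\omega S$. By Weierstrass preparation, it is a unit times a polynomial of degree at most $M-1$ along each $\omega$-line. Hence $|\partial_\omega f|\lesssim L^{M-1}\tau H_f/W$ on the lengthened segment. It follows that
$$|f|\lesssim H_f+L^M\tau H_f=2H_f\quad\text{on }B_\rho^+ .$$

Applied to the coordinates $t_1,\dots,t_n$, this shows that $\Omega$ on $B_\rho^+$ is at least a constant times its size on $B_\rho$. Applied to $f_k$ and combined with (2), it gives
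$$\rho^{a_i-\kappa_i/M}\lesssim\mu(B_\rho^+)\lesssim\rho^{\beta m_{k,i}} .$$
So $a_i\ge\beta m_{k,i}+\kappa_i/M$, and (5) finishes the proof. ∎

### 5.4. Conclusion

If $q\le2n$, interpolate Lemma 6 with (7) at an exponent slightly larger than $2n$. Note that on this range $\Gamma_n$ is the affine function of $1/q$ equal to $\frac1n$ at $q=2$ and to $\frac1{2n}$ at $q=2n$. If $q>2n$, use (7) directly. Since $\theta_j\le1$ and $\beta<\Gamma_n(q)$, in both cases we obtain numbers $0<\gamma_0<\beta<\gamma_1$ with
$$\mathcal R_q(P_\ell,\Psi_j)\lesssim(1+\ell)\min\{2^{-\gamma_0\ell},\ (2^\ell\theta_j)^{-\gamma_1}\}.$$

Take the geometric mean with weight $\vartheta$ on the second term, where $\vartheta$ is slightly less than $\beta/\gamma_1$. Then $\vartheta\gamma_1<\beta$ and $(1-\vartheta)\gamma_0+\vartheta\gamma_1>\beta$. So (P2) holds with some $\gamma>\beta$ and $e=\vartheta\gamma_1\kappa/n$. Lemma 7 gives (P4), and Proposition 4 completes the proof. ∎

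## 6. Proof of Theorem 2

For $t=(s,x_2,\dots,x_r,u)$ with $u\in\mathbb R^d$, put $w_j=x_j-s^j$, $v=|u|^2-s^D$, and
$$S=s^A+\sum_{j=2}^rw_j^L+v^k .$$
Here $A,L,k$ are even, $A\ge(r+1)L$, and $D/A<1/k$. The terms $w_j^L$ concentrate the measure near a moment curve. The term $v^k$, inspired by Varchenko's example [V], supplies a density vanishing to high order at $s=0$. Set
$$b=1+\frac{D(d-2)}2,\qquad\delta_0=\frac{r-1}L+\frac1k,\qquad\delta=\frac bA+\delta_0 .$$

If $S<\varepsilon<1$, then $|s|<\varepsilon^{1/A}$, $|w_j|<\varepsilon^{1/L}$, $|v|<\varepsilon^{1/k}$ and $|u|^2\lesssim\varepsilon^{D/A}$. In polar coordinates, $du$ becomes a constant times $|u|^{d-2}dv$. Therefore
$$|\{S<\varepsilon\}|\lesssim\varepsilon^\delta.\tag{9}$$

### Proof of (a)

Take $L$ and $A$ large, and take $D/A$ slightly larger than $2\gamma/(d-2)$. Then $b/A>\gamma$, and $\delta$ is as close to $\gamma+1/k$ as we wish. Since $b/A>\gamma$, we can choose $\beta$ with
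$$\frac{b+\gamma}{A+1}+\delta_0<\beta<\delta.\tag{10}$$

Suppose $T:L^q\to L^q_\beta$ for every admissible $K$ supported in some closed ball about $0$. By the closed graph theorem, the norm is controlled by the admissibility constant.

Let $\chi$ be a cutoff supported in $[1,4]$ and equal to $1$ on $[2,3]$. Let $\chi_0$ be a cutoff supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$. For a small fixed $c_0$ and $\rho\to0$, the kernels
$$K=\chi(s/\rho)\,\chi_0(v/\rho^D)\,(|u|^2/\rho^D)^{1-d/2}\prod_{j=2}^r\chi_0(w_j/c_0)$$
are uniformly admissible and supported in that ball.

Put $G(\sigma)=(\sigma,\dots,\sigma^r,\sigma^A)$ and $\eta=(\rho\xi_1,\dots,\rho^r\xi_r,\rho^A\lambda)$. When the frequency dual to $u$ is zero, the multiplier factors exactly:
$$\hat\nu(\xi,0,\lambda)=C\rho^b\,m(\eta)\int e^{-i\lambda v^k}\chi_0\Big(\frac v{\rho^D}\Big)dv\ \prod_{j=2}^r\int e^{-i(\lambda w^L+\xi_jw)}\chi_0\Big(\frac w{c_0}\Big)dw,\tag{11}$$
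where $m(\eta)=\int e^{-i\eta\cdot G(\sigma)}\chi(\sigma)\,d\sigma$. By de Leeuw's restriction theorem,
$$\mathfrak m(\eta)=(1+|\xi|^2+\lambda^2)^{\beta/2}\hat\nu(\xi,0,\lambda)$$
is an $L^q(\mathbb R^{r+1})$ multiplier of norm $O(1)$.

We contradict this by a randomization of the kind used for curves in [OS] and [BGHS]. Let $R$ be a large integer, $\rho=R^{-r-1}$, and $\sigma_l=2+l/R$ for $1\le l\le R$. Choose $\eta^l$ so that, up to an additive constant, $\eta^l\cdot G(\sigma)$ equals $R^{r+1}$ times the difference between $\sigma^A$ and its Taylor polynomial of degree $r$ at $\sigma_l$.

Consider $\eta=\eta^l+\zeta$ with $|\zeta|\le cR$, where $c$ is small. Substituting $\sigma=\sigma_l+y/R$ gives
$$m(\eta)=R^{-1}e^{-i\eta\cdot G(\sigma_l)}\Big(\int_{\mathbb R}e^{-iC_ly^{r+1}}dy+E\Big),\qquad C_l\approx1 .$$
Here $E$ is uniformly as small as we wish when $c$ is small and $R$ is large. Indeed, the phases are close on bounded $y$-intervals, and the tails $|y|>y_0$ are $O(y_0^{-r})$ by integration by parts. The displayed integral has modulus $\approx1$.

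At these frequencies,
$$\lambda=\rho^{-A-1}(1+o(1)),\qquad|\xi_j|\lesssim\rho^{-r-1}=o(\lambda^{1/L}),\qquad\lambda\rho^{Dk}\to\infty .$$
So the product of the other integrals in (11) is $\lambda^{-\delta_0}(C'+o(1))$ with $C'\ne0$. We conclude that
$$\mathfrak m(\eta^l+\zeta)=\mathcal A_l\,e^{-i\zeta\cdot G(\sigma_l)}(1+E_l(\zeta)),\qquad|E_l|\le\tfrac12,$$
where $|\mathcal A_l|\approx\mathcal A:=R^{-1}\rho^{\,b-(A+1)(\beta-\delta_0)}$.

Take a nonzero Schwartz function $\varphi$ with $\hat\varphi\ge0$ supported in $|\zeta|\le c$. Let $f_l(x)=e^{i\eta^l\cdot x}\varphi(R(x+G(\sigma_l)))$. The points $G(\sigma_l)$ are $1/R$-separated, so for any choice of signs
$$\Big\|\sum\pm f_l\Big\|_q\lesssim R^{1/q}R^{-(r+1)/q}.$$
On the other hand, $|\mathfrak m(D)f_l|\gtrsim\mathcal A$ on a common ball of radius $\approx1/R$ about $0$. Khintchine's inequality therefore gives
$$1\gtrsim\mathcal A\,R^{1/2-1/q}=\rho^{\,b+\gamma-(A+1)(\beta-\delta_0)} .$$
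By (10) the exponent is negative, which is a contradiction as $\rho\to0$. ∎

### Proof of (b)

Here $r=d=k=4$, $L=100$, $A=500$ and $D=109$. So (9) holds with $\delta=\frac{110}{500}+\frac3{100}+\frac14=\frac12$.

The Hessian of $S$ vanishes only at the origin. To see this, note first that $\partial_{x_j}^2S=0$ forces $w_j=0$. The Hessian in $u$ is $48v^2\,u\otimes u+8v^3I$, and its vanishing forces $v=0$. Then $\partial_s^2S=0$ forces $s=0$, and hence $t=0$.

It follows that a nonzero affine function restricted to $\Sigma$ vanishes to order at most $2$ at each point, unless it is a multiple of $S$ and the point is $t=0$. Locally its sublevel sets have measure $O(\varepsilon^{1/2})$, by van der Corput's sublevel estimate in the first case and by (9) in the second. This proves the integrability for all $p>2$.

Now let $\varepsilon=\rho^{501}$, and let $\sum_{j=0}^4c_js^j$ be the Taylor polynomial of degree $4$ of $s^{500}$ at $s=\rho$. Then $|c_j|\lesssim\rho^{500-j}$. Put $\ell(t)=c_1s+\sum_{j=2}^4c_jx_j$ and
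$$E=\{|s-\rho|\le\rho^{6/5},\ \ |w_j|\le\varepsilon^{1/100},\ \ |v|\le\varepsilon^{1/4}\}.$$
On $E$, the Taylor remainder is $O(\rho^{495}\rho^6)$, and $|c_jw_j|\lesssim\rho^{496}\rho^{5.01}$. Hence $|S-c_0-\ell|\lesssim\varepsilon$ on $E$. Moreover,
$$|E|\approx\rho^{6/5}\cdot\varepsilon^{3/100}\cdot\rho^{109}\varepsilon^{1/4}=\rho^{250.48}=\varepsilon^{\frac12-\frac1{25050}} .$$

For $y=(y',y_9)\in\mathbb R^8\times\mathbb R$, let $H(y)=y_9-\ell(y')$. Let $f$ be the indicator of $\{|y|\le C,\ |H(y)|\le C\varepsilon\}$, so that $\|f\|_p\approx\varepsilon^{1/p}$. For $|y'|\le1$ and $1\le y_9\le2$, choose $\lambda=H(y)/(1+c_0)\approx1$. Then for $t\in E$,
$$H\big(y-\lambda(t,1+S(t))\big)=-\lambda\,(S(t)-c_0-\ell(t))=O(\varepsilon).$$
So $\mathcal Mf\gtrsim|E|$ on a set of measure $\approx1$. Boundedness on $L^p$ would require $|E|\lesssim\varepsilon^{1/p}$, which fails when $\frac1p>\frac12-\frac1{25050}$. ∎
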